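\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\var}{Var}

\newtheorem{theor}{Theorem}[section]
\newtheorem{propo}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dy}{\mathrm{dy}}

\begin{document}

\title[Weak type constants for $\ell^q$ balls and cubes]
{Weak type constants for maximal operators over $\ell^q$ balls and cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the best constant in the weak type $(1,1)$ inequality for the centered
Hardy--Littlewood maximal operator associated with a symmetric convex body in $\R^d$.
For $\ell^q$ balls, $2<q<\infty$, this constant is shown to be at least
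$c_q\log d/\sqrt{\log\log d}$, so the question of Stein and Str\"omberg on dimension-free
bounds has a negative answer for these bodies. For cubes the lower bound $cd^{1/4}$ is raised to
$c\sqrt d$. Finally, the bound $O(\log d)$, valid for dyadic radii and all symmetric convex
bodies, is proved to be optimal up to a factor $\sqrt{\log\log d}$.
\end{abstract}
\maketitle

\section{Introduction} \label{sec:intro}

In \cite{SS} Stein and Str\"omberg asked whether the centered Hardy--Littlewood maximal operator
satisfies the weak type $(1,1)$ inequality with a constant independent of the dimension.
The question makes sense for every norm, and the $\ell^q$ norms are its basic test cases.

Given a convex body $K\subset\R^d$, symmetric about the origin, let
$$
M_Kf(x)=\sup_{r>0}\frac{1}{|rK|}\int_{rK}|f(x-y)|\,dy,
$$
and let $\Theta(K)$ be the smallest constant such that
$$
\lambda\,|\{M_Kf>\lambda\}|\le\Theta(K)\|f\|_1,\qquad \lambda>0,\quad f\in L^1(\R^d).
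$$
When the supremum is restricted to $r\in2^{\mathbb Z}$, the corresponding constant is denoted by
$\Theta_{\dy}(K)$. For all $K$ and $d\ge2$ one has
\begin{equation} \label{upper}
\Theta(K)\lesssim d\log d,\qquad \Theta_{\dy}(K)\lesssim\log d,
\end{equation}
see \cite{SS} for the first estimate and \cite{NT} for the second. Naor and Tao \cite{NT} extended
both estimates to a class of metric measure spaces and showed that they are sharp in that class.
Their examples, however, are not normed spaces.

For $1<p\le\infty$ the $L^p$ norms of $M_K$, with $K$ the unit ball $B_q^d$ of $\ell_q^d$, are bounded
in $d$. This is due to Stein for $q=2$, to M\"uller \cite{Mu} for $1\le q<\infty$, and to Bourgain
\cite{Bo} for $q=\infty$; an account of the whole subject is given in \cite{DGM}. At the endpoint
$p=1$, Aldaz \cite{Al} proved that $\Theta(B_\infty^d)\to\infty$. Aubrun \cite{Au} obtained the rate
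$(\log d)^{1-\epsilon}$, and Iakovlev and Str\"omberg \cite{IS} the rate $d^{1/4}$. These proofs count
integer points in cubes and depend on the flatness of the faces. To the best of our knowledge,
$d^{1/4}$ has remained the best lower bound for cubes, and the boundedness of $\Theta(B_q^d)$ has not
been decided for any fixed $q<\infty$.

In this article we answer the question for all $2<q<\infty$, by showing that
$$
\Theta(B_q^d)\ge c_q\,\frac{\log d}{\sqrt{\log\log d}}.
$$
The same growth occurs for bodies within any prescribed Banach--Mazur distance $1+\epsilon$ of the
Euclidean ball. We also prove that $\Theta(B_\infty^d)\gtrsim\sqrt d$, and that the second estimate in
\eqref{upper} is sharp for normed spaces up to a factor $\sqrt{\log\log d}$. The range
$1\le q\le2$, which contains the Euclidean ball, is not settled here. Nor do we determine the exact
order of growth for any $q$.

The method resembles one from another area. In their study of the Dunkl harmonic oscillator, Nowak and
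Stempak \cite{NS} split a multi-dimensional kernel into components according to the parity in each
variable, every component being a tensor product. They then write each component, by Schl\"afli's
formula of Poisson type, as a positive average of elementary kernels. In \cite{NS} these two devices
yield upper bounds, whereas our argument yields lower bounds. A positive integral formula places a
tensor product kernel below $M_K$. Parity components then serve to tell its dilations apart: each of
$n$ dilations is made to annihilate all but one of $n$ chosen components. The remaining tools are
classical. Periodic test measures were used in this problem by Men\'arguez and Soria \cite{MS} and in
\cite{Al,Au,IS}, and we also rely on Lagrange's interpolation polynomials, Riesz products,
Cram\'er's change of measure and Sidon's argument for lacunary frequencies.

The paper is arranged as follows. Section \ref{sec:gen} contains a general criterion for lower bounds.
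Section \ref{sec:prod} deals with tensor product kernels and their parity components. The main
results (Theorems \ref{thm:q}, \ref{thm:cube} and \ref{thm:dy}) are stated in Section \ref{sec:main},
together with an application to almost Euclidean bodies. Three technical statements used on the way
are proved in Section \ref{sec:est}.

Our notation is as follows. A function on $\R^d$ is called periodic if it is invariant under some
lattice $\Gamma$ of full rank. In that case $\PP$, $\E$ and $\var$ refer to the normalized Lebesgue
measure on $\R^d/\Gamma$. For an even integrable function $\phi$ on $\R^m$ we put
$\widehat\phi(\xi)=\int\phi(y)\cos\langle\xi,y\rangle\,dy$ and $\phi_t(y)=t^{-m}\phi(y/t)$.
The relation $a\lesssim b$ means that $a\le Cb$, with $C$ independent of the dimension and of the
number of radii, and $a\simeq b$ means that $a\lesssim b\lesssim a$.

\section{The general setting} \label{sec:gen}

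We say that a kernel $\Psi$ on $\R^d$ is \emph{subordinate} to $K$ if
$$
\Psi=\int_0^\infty\frac{\mathbf 1_{rK}}{|rK|}\,\Pi(dr)
$$
for a probability measure $\Pi$. Then $\Psi*g\le M_Kg$ for $g\ge0$, and all dilates of $\Psi$ are
subordinate to $K$ as well. The following standard transference allows us to work with periodic
functions.

\begin{propo} \label{transfer}
Let $\Psi_1,\ldots,\Psi_n$ be subordinate to $K$, and let $f\ge0$ be bounded and periodic, with
$\E f=1$. Then
$$
\lambda\,\PP\Big(\max_j\Psi_j*f>\lambda\Big)\le\Theta(K),\qquad\lambda>0.
$$
If each $\Psi_j$ equals $\mathbf 1_{rK}/|rK|$ for some $r\in2^{\mathbb Z}$, then $\Theta(K)$ may be
replaced by $\Theta_{\dy}(K)$.
\end{propo}

\begin{proof}
Let $Q$ be a fundamental parallelepiped centered at the origin. Given $0<\epsilon<\lambda$, choose
$L$ so that $\|f\|_\infty\int_{\R^d\setminus LQ}\Psi_j<\epsilon$ for all $j$. For $R\in\mathbb N$ and
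$L\in\mathbb N$ as above put $g=f\mathbf 1_{(R+L)Q}$. On $RQ$ we have
$M_Kg\ge\Psi_j*g\ge\Psi_j*f-\epsilon$. Since $RQ$ consists of $R^d$ translates of $Q$,
$$
(\lambda-\epsilon)R^d\,\PP\Big(\max_j\Psi_j*f>\lambda\Big)\le\Theta(K)(R+L)^d.
$$
Let $R\to\infty$ and then $\epsilon\to0$. The dyadic case is identical.
\end{proof}

In all our examples $F_j=\Psi_j*f$ is a product of independent factors. If $\log F_j$ has standard
deviation $S$, then a single $F_j$ contributes about $1/S$ to the weak type constant, at the level
$\exp\E(F_j\log F_j)$. The next result says that these contributions add up, provided that the levels
agree and the $F_j$ are almost mutually singular.

\begin{propo} \label{select}
For every $B\ge2$ there is $\eta>0$ with the following property. Let $\Omega=\prod_\nu\Omega_\nu$ be
a finite product of probability spaces. For $j=1,\ldots,n$ let $F_j=\prod_\nu u_{j,\nu}$, where
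$u_{j,\nu}\colon\Omega_\nu\to[1/B,B]$ and $\E u_{j,\nu}=1$. Assume that there are $H\in\R$ and
$S\ge1/\eta$ such that, for every $i$,
\begin{itemize}
\item[(a)] $S^2/B\le\sum_\nu\var(u_{i,\nu})\le BS^2$;
\item[(b)] $|\E(F_i\log F_i)-H|\le BS$;
\item[(c)] $\sum_{j\ne i}\E\sqrt{F_iF_j}\le\eta$.
\end{itemize}
Then
$$
e^H\,\PP\Big(\max_jF_j>e^H\Big)\ge\eta\,\frac nS.
$$
\end{propo}

The proof is a second moment argument and is given in Section \ref{sec:est}.

\section{Preliminaries to the product case} \label{sec:prod}

Let $X=(\R^m,\|\cdot\|_X)$ be a normed space and $1\le q\le\infty$. By $B_q^N(X)$ we denote the unit
ball in $\R^{mN}$ of the norm
$$
\|x\|=\big\|(\|x_1\|_X,\ldots,\|x_N\|_X)\big\|_{\ell_q^N},\qquad x_1,\ldots,x_N\in\R^m.
$$
Thus $B_q^N(\R)=B_q^N$. Let $\phi$ be the probability density on $\R^m$ proportional to
$\exp(-\|y\|_X^q)$ if $q<\infty$, and to the indicator of the unit ball of $X$ if $q=\infty$.

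The tensor power $\phi^{\otimes N}$ is subordinate to $K=B_q^N(X)$. For $q=\infty$ it is the
normalized indicator of $K$. For $q<\infty$ it is a multiple of
$e^{-\|x\|^q}=\int_{\|x\|}^\infty qr^{q-1}e^{-r^q}dr$, so that, with $d=mN$,
\begin{equation} \label{poisson}
\phi^{\otimes N}=\int_0^\infty\frac{\mathbf 1_{rK}}{|rK|}\,\Pi(dr),\qquad
\Pi(dr)=\frac{q\,r^{d+q-1}e^{-r^q}}{\Gamma(1+d/q)}\,dr.
\end{equation}

We shall need a zero of $\widehat\phi$. For Euclidean $X$ and $q=\infty$, Poisson's integral
identifies $\widehat\phi$ with a normalized Bessel function, and zeros are plentiful. In general we
have the following.

\begin{lemma} \label{zero}
Assume that either $2<q\le\infty$, or $1\le q\le2$ and $X$ is not isometric to a subspace of $L^q$.
Then $\widehat\phi(\xi)=0$ for some $\xi\in\R^m\setminus\{0\}$.
\end{lemma}

\begin{proof}
Otherwise $\widehat\phi>0$, because $\widehat\phi$ is real, continuous and $\widehat\phi(0)=1$. As
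$\phi$ is continuous at the origin, $\widehat\phi$ is then integrable, and $\phi$ agrees a.e.\ with a
continuous positive definite function. This is impossible for $q=\infty$. For $q<\infty$, the
function $\psi(y)=\exp(-\|y\|_X^q)$ would be the cosine transform of a probability measure. From
$1-\cos2a\le4(1-\cos a)$ we get $1-\psi(2y)\le4(1-\psi(y))$, and $y\to0$ gives $q\le2$. Finally, for
$1\le q\le2$ the theorem of Bretagnolle, Dacunha-Castelle and Krivine \cite{BDK} states that $\psi$
is positive definite only if $X$ is isometric to a subspace of $L^q$.
\end{proof}

Fix such a $\xi$ and put $\omega(s)=\widehat\phi(s\xi)$, so that $\omega(0)=1$ and $\omega(1)=0$.
Given $t_1,\ldots,t_n>0$, consider the functions
$$
e_\varepsilon(y)=\prod_{l:\,\varepsilon_l=1}\sin\frac{\langle\xi,y_l\rangle}{t_l},
\qquad\varepsilon\in\{0,1\}^n,\quad y=(y_1,\ldots,y_n)\in(\R^m)^n.
$$
There is one of them in each parity class: $e_\varepsilon$ is even in $y_l$ if $\varepsilon_l=0$, and
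odd if $\varepsilon_l=1$. Since $\phi$ is even, the tensor product kernel acts on each component
separately,
\begin{equation} \label{parity}
\phi_t^{\otimes n}*e_\varepsilon=\Big(\prod_{l:\,\varepsilon_l=1}\omega(t/t_l)\Big)e_\varepsilon.
\end{equation}
In particular, the dilation $t=t_i$ annihilates every component that is odd in $y_i$.

This suggests a definition. Let $\psi_1,\ldots,\psi_n$ be probability densities on $\R^b$, and let
$\chi_1,\ldots,\chi_n$ be periodic functions on $\R^b$ with values in $[-1,1]$. We say that they form
a \emph{separated system} with parameters $0<\rho\le1/2$ and $v>0$ if the $\chi_j$ have a common
distribution, with mean $0$ and variance $v$, and
$$
\psi_i*\chi_j=0\quad(i\ne j),\qquad \psi_j*\chi_j=\rho_j\chi_j,\quad \rho_j\in\R,\ |\rho_j|\ge\rho.
$$

\begin{lemma} \label{lagrange}
Under the assumptions of Lemma \ref{zero} there is $A=A(X,q)\ge2$ such that, for every $n\ge2$, the
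kernels $\psi_j=\phi_{t_j}^{\otimes n}$, with suitable $t_1,\ldots,t_n$, belong to a separated system
on $\R^{mn}$ with $\rho=A^{-n}$ and $v=2^{1-n}$.
\end{lemma}

\begin{proof}
The density $\phi$ decays at least exponentially, so $\omega$ is real analytic. As
$\omega\not\equiv0$, there are $c>0$, $\kappa\in\mathbb N$ and $0<\delta<1$ such that
$$
|\omega(s)|\ge c|s-1|^\kappa,\qquad|s-1|\le\delta.
$$
Put $t_j=1+\delta j/n$, and let $\chi_j=e_\varepsilon$, where $\varepsilon$ has its only zero entry in
the $j$th place. Each $\chi_j$ is distributed as a product of $n-1$ independent sines of uniform
angles, so its mean is $0$ and its variance is $2^{1-n}$. By \eqref{parity}, $\psi_i*\chi_j=0$ for
$i\ne j$, and $\rho_j=\prod_{l\ne j}\omega(t_j/t_l)$. Now
$\delta|j-l|/(2n)\le|t_j/t_l-1|\le\delta$, and
$$
\prod_{l\ne j}|j-l|=(j-1)!\,(n-j)!\ge\frac{(n-1)!}{2^{n-1}}\ge\Big(\frac n{2e}\Big)^{n-1}.
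$$
Hence $|\rho_j|\ge\big(c(\delta/4e)^\kappa\big)^{n-1}\ge A^{-n}$ for a suitable $A$.
\end{proof}

The signals $\rho_j\chi_j$ are exponentially weak, but they can be amplified by using many
independent copies.

\begin{propo} \label{amplify}
Consider a separated system on $\R^b$ with parameters $\rho$ and $v$, where $n$ exceeds an absolute
constant. Let $N_0=\lceil16\rho^{-2}v^{-1}\log n\rceil$. Then there are $\lambda>0$ and a bounded
periodic function $f\ge0$ on $(\R^b)^{nN_0}$, with $\E f=1$, such that
$$
\lambda\,\PP\Big(\max_j\psi_j^{\otimes nN_0}*f>\lambda\Big)\gtrsim\frac n{\sqrt{\log n}}.
$$
The implicit constant is absolute.
\end{propo}

\begin{proof}
Label the variables as $x_{j,k}\in\R^b$, $1\le j\le n$, $1\le k\le N_0$, and take the Riesz product
$$
f=\prod_{j=1}^n\prod_{k=1}^{N_0}\Big(1+\frac\rho{\rho_j}\,\chi_j(x_{j,k})\Big).
$$
Then $f\ge0$, $\E f=1$, and
$$
F_j:=\psi_j^{\otimes nN_0}*f=\prod_{k=1}^{N_0}\big(1+\rho\,\chi_j(x_{j,k})\big).
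$$
The $F_j$ are independent and identically distributed, and their factors take values in $[1/2,3/2]$.
So (a) and (b) of Proposition \ref{select} hold with $B=2$, $H=\E(F_1\log F_1)$ and
$S^2=N_0\rho^2v\in[16\log n,16\log n+1]$. Since $\sqrt{1+s}\le1+s/2-s^2/16$ for $|s|\le1/2$, we have
$$
\E\sqrt{F_iF_j}=\Big(\E\sqrt{1+\rho\chi_1}\Big)^{2N_0}\le e^{-S^2/8}\le n^{-2},\qquad i\ne j.
$$
Thus (c) and $S\ge1/\eta$ hold for large $n$, and Proposition \ref{select} applies.
\end{proof}

\section{Lower bounds for the weak type constants} \label{sec:main}

We begin with $\ell^q$ sums. The choice $X=\R$ gives the result for $\ell^q$ balls announced in the
Introduction.

\begin{theor} \label{thm:q}
Let $X$ be a finite-dimensional normed space. Assume that either $2<q\le\infty$, or $1\le q\le2$ and
$X$ is not isometric to a subspace of $L^q$. Then there is $c=c(X,q)>0$ such that
$$
\Theta\big(B_q^N(X)\big)\ge c\,\frac{\log N}{\sqrt{\log\log N}},\qquad N\ge3.
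$$
In particular, $\Theta(B_q^d)\to\infty$ as $d\to\infty$, for every $2<q<\infty$.
\end{theor}

\begin{proof}
Since $\Theta\ge1$, we may assume that $N$ is large. Apply Proposition \ref{amplify} to the system
from Lemma \ref{lagrange}. The resulting function $f$ depends on $n^2N_0$ variables from $\R^m$, and
$$
n^2N_0=n^2\big\lceil16A^{2n}2^{n-1}\log n\big\rceil\le A_1^n
$$
for some $A_1=A_1(X,q)>1$. Take $n=\lfloor\log N/\log A_1\rfloor$, and regard $f$ as a function on
$(\R^m)^N$ that does not depend on the remaining variables. By \eqref{poisson} and the comment
preceding it, the kernels $\phi_{t_j}^{\otimes N}$ are subordinate to $B_q^N(X)$. Proposition
\ref{transfer} therefore gives $\Theta(B_q^N(X))\gtrsim n/\sqrt{\log n}$.
\end{proof}

For $X=\R$ and $1\le q\le2$ the function $\widehat\phi$ is a multiple of a stable density. It has no
zeros, and the argument gives nothing.

We pass to cubes. They allow about $d$ radii in place of $\log d$, and the difficulty is to keep the
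level in Proposition \ref{select} (b) fixed for all of them. For the integer lattice this is possible
only on a short interval of radii. We use instead different periods in different variables.
Given $\theta_1,\ldots,\theta_d>0$, let $\mu$ be the product of the measures
$\theta_\nu\sum_{k\in\mathbb Z}\delta_{k\theta_\nu}$. Its average over the cube $x+[-t,t]^d$ equals
\begin{equation} \label{cubeav}
F_t(x)=\prod_{\nu=1}^du_{t,\nu}(x_\nu),\qquad
u_{t,\nu}(x_\nu)=\frac{\theta_\nu}{2t}\,\#\big(\theta_\nu\mathbb Z\cap[x_\nu-t,x_\nu+t]\big).
\end{equation}
The factors are independent and have mean one. The next lemma is proved in Section \ref{sec:est}.

\begin{lemma} \label{periods}
Let $J=[e^{1/30},e^{1/15}]$. For every $d$ there are $\theta_1,\ldots,\theta_d\in[1,e^{1/10}]$ such
that, for $t,t'\in J$ and with absolute constants,
\begin{itemize}
\item[(i)] $1/3\le u_{t,\nu}\le3$ a.e., and $\sum_\nu\var(u_{t,\nu})\simeq d$;
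\item[(ii)] $|\E(F_t\log F_t)-\E(F_{t'}\log F_{t'})|\lesssim1$;
\item[(iii)] $\E\sqrt{F_tF_{t'}}\le\exp(-cd|t-t'|)$, where $c>0$.
\end{itemize}
\end{lemma}

\begin{theor} \label{thm:cube}
There is an absolute constant $c>0$ such that
$$
\Theta\big([-1,1]^d\big)\ge c\sqrt d,\qquad d\ge1.
$$
\end{theor}

\begin{proof}
Again we may assume that $d$ is large. By (i) and (ii), any choice of radii $t_j\in J$ satisfies
(a) and (b) of Proposition \ref{select}, with $S=\sqrt d$ and an absolute $B$. This fixes $\eta$.
Let $t_1,\ldots,t_n$ be a maximal arithmetic progression in $J$ with step $A/d$. By (iii), the sum in
(c) does not exceed $2\sum_{k\ge1}e^{-cAk}$, which is at most $\eta$ for a large absolute $A$. Then
$n\simeq d$, and for some $\lambda>0$
$$
\lambda\,\PP\Big(\max_jF_{t_j}>\lambda\Big)\gtrsim\sqrt d.
$$
It remains to replace $\mu$ by a function. Let $f_\epsilon$ be the average of $\mu$ over cubes of side
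$\epsilon$. It is bounded, periodic and has mean one. As $\epsilon\to0$, the average of $f_\epsilon$
over $x+[-t_j,t_j]^d$ tends to $F_{t_j}(x)$ whenever the boundary of this cube contains no atom of
$\mu$, hence for a.e.\ $x$. Proposition \ref{transfer} and Fatou's lemma finish the proof.
\end{proof}

For dyadic radii we are free to design the body. What is needed is a Fourier transform that vanishes
along a long geometric progression, except at its middle term. Put
$$
\xi_k=\frac{8\pi}{15}\,16^k,\qquad k\ge1.
$$

\begin{lemma} \label{planar}
For every $n\ge2$ there is an even concave function $g$ on $[-1,1]$, positive on $(-1,1)$ and
extended by zero, such that $\widehat g(0)\le1$ and
$$
\widehat g(\xi_n)=\frac1{2\xi_n^2},\qquad
\widehat g(\xi_k)=0\quad\text{for }1\le k\le2n-1,\ k\ne n.
$$
\end{lemma}

This is also proved in Section \ref{sec:est}.

\begin{theor} \label{thm:dy}
With the supremum taken over all symmetric convex bodies in $\R^d$, $d\ge3$,
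$$
\frac{\log d}{\sqrt{\log\log d}}\lesssim\sup_K\Theta_{\dy}(K)\lesssim\log d.
$$
\end{theor}

\begin{proof}
The upper bound is the known estimate in \eqref{upper}. For the lower bound, with $d$ large, take $g$
from Lemma \ref{planar} and consider the symmetric convex body
$$
D=\{(y,z)\in\R^2:|y|\le1,\ |z|\le g(y)\}.
$$
For $j=1,\ldots,n$ let $\psi_j$ be the normalized indicator of $16^jD$, and let
$\chi_j(y,z)=\sin(16^{-j}\xi_ny)$. The first marginal of the uniform distribution on $D$ has density
$g/\widehat g(0)$. Hence
$$
\psi_i*\chi_j=\frac{\widehat g(\xi_{n+i-j})}{\widehat g(0)}\,\chi_j,
$$
and we have a separated system on $\R^2$ with $\rho=1/(2\xi_n^2)$ and $v=1/2$. In Proposition
\ref{amplify} we then have $2nN_0\le A^n$, with an absolute $A>1$. Choose
$n=\lfloor\log d/\log A\rfloor$ and
$$
K=D^{nN_0}\times[-1,1]^{d-2nN_0}.
$$
On functions of the first $2nN_0$ variables, averaging over $16^jK$ is convolution with
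$\psi_j^{\otimes nN_0}$. Propositions \ref{amplify} and \ref{transfer} give
$\Theta_{\dy}(K)\gtrsim n/\sqrt{\log n}$.
\end{proof}

Theorem \ref{thm:q} has a consequence for the Euclidean case of the problem. It shows that a
dimension-free bound there, if true, cannot survive a small perturbation of the norm.

\begin{corol} \label{near}
For every $\epsilon>0$ there are symmetric convex bodies $K_N\subset\R^{2N}$ such that
$$
B_2^{2N}\subset K_N\subset(1+\epsilon)B_2^{2N},\qquad\lim_{N\to\infty}\Theta(K_N)=\infty.
$$
\end{corol}

\begin{proof}
Let $X=\ell_p^2$, where $p>2$ and $2^{1/2-1/p}\le1+\epsilon$, and put $K_N=B_2^N(X)$. The inclusions
follow from $\|y\|_p\le\|y\|_2\le(1+\epsilon)\|y\|_p$, $y\in\R^2$. The space $X$ is not Euclidean, so
it does not embed isometrically in $L^2$, and Theorem \ref{thm:q} applies with $q=2$.
\end{proof}

\section{Estimates of level sets and of one-dimensional averages} \label{sec:est}

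Three statements remain to be proved. For the first we use the Berry--Esseen theorem
\cite[Chapter XVI]{Fe} in the following form. Let $Y$ be a sum of independent variables, each bounded
in absolute value by $a$, and let $\var Y=\sigma^2>0$. Then for every interval $I$ the probability of
$Y\in I$ differs by at most $Ca/\sigma$ from that for the normal variable with the same mean and
variance. Here $C$ is absolute.

\begin{proof}[Proof of Proposition \ref{select}]
All constants in this proof depend only on $B$. For $1\le i,j\le n$, possibly equal, let $\Q_{ij}$ be
the probability measure with density $\sqrt{F_iF_j}/\E\sqrt{F_iF_j}$. It is a product measure, and the
densities of its factors lie in $[B^{-2},B^2]$. Under $\Q_{ij}$ the variable $\log F_i$ is a sum of
independent terms bounded by $\log B$. Its variance is comparable with $S^2$. This follows from (a),
the identity $\var(u)=\frac12\iint|u(x)-u(x')|^2$, and the fact that the logarithm is bi-Lipschitz on
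$[1/B,B]$.

Let $W\ge1$ be a constant to be chosen, assume that $S\ge W$, and put
$$
E_i=\{H<\log F_i\le H+W\}.
$$
The Berry--Esseen theorem gives
\begin{equation} \label{conc}
\Q_{ij}(E_i)\le C_1\frac WS.
\end{equation}
Under $\Q_{ii}$, which has density $F_i$, the mean of $\log F_i$ is $\E(F_i\log F_i)$. By (b), the
interval $(H,H+W]$ lies within distance $(B+1)S$ of this mean. The approximating normal density is at
least $c_1/S$ there, so
$$
\Q_{ii}(E_i)\ge\frac{c_1W-C_2}S.
$$
Fix $W$ so that $c_1W-C_2\ge1$. Since $F_i\le e^{H+W}$ on $E_i$, we get
$$
\PP(E_i)\ge e^{-H-W}\Q_{ii}(E_i)\ge\frac{e^{-H-W}}S.
$$
On $E_i\cap E_j$ we have $\sqrt{F_iF_j}>e^H$. Hence, by \eqref{conc},
$$
\PP(E_i\cap E_j)\le e^{-H}\,\E\sqrt{F_iF_j}\;\Q_{ij}(E_i)\le\frac{C_1We^{-H}}S\,\E\sqrt{F_iF_j}.
$$
Bonferroni's inequality and (c) now yield
$$
\PP\Big(\bigcup_iE_i\Big)\ge\sum_i\PP(E_i)-\sum_{i<j}\PP(E_i\cap E_j)
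\ge e^{-H}\,\frac nS\,\big(e^{-W}-C_1W\eta\big).
$$
It suffices to choose $\eta\le1/W$ so small that the last bracket is at least $\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{periods}: the choice of the periods]
Let $\delta=1/10$, and consider first a single variable with period $\theta$, where
$\theta,t\in[1,e^\delta]$. Put $s=2t/\theta$, so that $1<s<3$. If $k<s<k+1$, the number of lattice
points counted in \eqref{cubeav} is $k+1$ with probability $s-k$, and $k$ otherwise. The factor $u$ is
this number divided by $s$. In particular $1/3\le u\le3$. Moreover
$$
h(s):=\E(u\log u)=\frac{\ell(s)}s-\log s,
$$
where $\ell$ is the piecewise linear function equal to $k\log k$ at the integers $k$. On $(k,k+1)$ we
have $\ell(s)=s\ell'(s)-b_k$, with $b_k=k(k+1)\log(1+1/k)$. Therefore
\begin{equation} \label{hprime}
sh'(s)=\frac{b_k}s-1,\qquad b_1=2\log2=1.386\ldots,\quad b_2=6\log\tfrac32=2.432\ldots.
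\end{equation}
Here $k=1$ when $t<\theta$, and $k=2$ when $t>\theta$. Since $b_1<2<b_2$, the function $h$ decreases
to the left of $s=2$ and increases to the right of it. We shall balance these two effects.

The function $H(t)=\E(F_t\log F_t)=\sum_\nu h(2t/\theta_\nu)$ is continuous and piecewise smooth.
By \eqref{hprime}, for $1<t<e^\delta$ different from all $\theta_\nu$,
\begin{equation} \label{Hprime}
2t^2H'(t)=b_1\sum_\nu\theta_\nu+(b_2-b_1)\sum_{\nu:\,\theta_\nu<t}\theta_\nu-2dt.
\end{equation}
Let $a=2d/(b_2-b_1)$ and $L=\lfloor\delta a\rfloor$. As $b_2-b_1>1$, we have $L\le d/5$. Given an
integer $0\le p\le d-L$, take as the periods the $L$ numbers $e^{l/a}$, $1\le l\le L$, the number $1$
repeated $p$ times, and the number $e^\delta$ repeated $d-L-p$ times. Comparison with an integral
gives
$$
\sum_{\nu:\,\theta_\nu<t}\theta_\nu=p+\int_0^{a\log t}e^{l/a}\,dl+O(1)=p+a(t-1)+O(1).
$$
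By the choice of $a$, the terms linear in $t$ in \eqref{Hprime} cancel, and
$$
2t^2H'(t)=\Lambda(p)+O(1),\qquad\Lambda(p)=b_1\sum_\nu\theta_\nu+(b_2-b_1)p-2d.
$$
Now
$$
\Lambda(0)\le(b_1e^\delta-2)d<0,\qquad\Lambda(d-L)\ge(b_2-2-2\delta)d>0,
$$
while $\Lambda(p+1)-\Lambda(p)=b_2-b_1e^\delta$ is an absolute constant. So $\Lambda(p)=O(1)$ for some
$p$. With this $p$ we have $H'=O(1)$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{periods}: the variance and the separation]
Call an index $\nu$ extreme if $\theta_\nu\in\{1,e^\delta\}$. There are at least $4d/5$ such indices.
For $t\in J$ and $\nu$ extreme, $s=2t/\theta_\nu$ stays in a fixed compact subinterval of $(2,3)$ or
of $(1,2)$. Hence
$$
\var(u_{t,\nu})=\frac{(s-k)(k+1-s)}{s^2}\simeq1.
$$
All the other variances are bounded, and (i) follows.

Next, let $t<t'$ belong to $J$, and let $\nu$ be extreme. The value of $k$ is the same for both radii,
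and the number of lattice points is nondecreasing in the radius. So this number passes from $k$ to
$k+1$ with probability $2(t'-t)/\theta_\nu\ge t'-t$. On that event
$$
\frac{u_{t',\nu}}{u_{t,\nu}}=\frac{k+1}k\cdot\frac t{t'}\ge\frac32\,e^{-\delta}>\frac43.
$$
Since both factors have mean one and are at least $1/3$,
$$
\E\sqrt{u_{t,\nu}u_{t',\nu}}=1-\frac12\,\E\big(\sqrt{u_{t',\nu}}-\sqrt{u_{t,\nu}}\big)^2\le1-c(t'-t).
$$
For the remaining indices the left side is at most $1$. Multiplying over $\nu$ gives (iii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{planar}]
We first check that for arbitrary signs $\epsilon_1,\ldots,\epsilon_{2n-1}$ there is $s\in[0,1/2]$
with
\begin{equation} \label{sidon}
\epsilon_k\cos(\xi_ks)\ge\frac12,\qquad1\le k\le2n-1.
\end{equation}
Every interval of length $8\pi/(3\xi_k)$ contains a closed interval of length $2\pi/(3\xi_k)$ on which
the $k$th inequality holds. We have $8\pi/(3\xi_1)<1/2$ and $2\pi/(3\xi_k)>8\pi/(3\xi_{k+1})$, so these
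intervals can be chosen nested, and \eqref{sidon} follows.

By \eqref{sidon} and the separation theorem, the convex hull of the compact curve
$$
\big\{(\cos(\xi_ks))_{k=1}^{2n-1}:0\le s\le1/2\big\}
$$
contains the cube $[-1/2,1/2]^{2n-1}$. Since $16^k\equiv1\pmod{15}$, all the numbers $\cos\xi_k$ are
equal to $\gamma=\cos(8\pi/15)$, and $|\gamma|<1/4$. Thus there is a probability measure $\Pi$ on
$[0,1/2]$ such that, for $1\le k\le2n-1$,
$$
\int\big(\cos(\xi_ks)-\cos\xi_k\big)\,\Pi(ds)=
\begin{cases}1/4,&k=n,\\0,&k\ne n.\end{cases}
$$
Define
$$
g(y)=\int\big(1-\max(|y|,s)\big)\,\Pi(ds),\qquad|y|\le1.
$$
This function is even, concave and positive on $(-1,1)$. Extended by zero, the integrand equals
$(1-|y|)_+-(s-|y|)_+$, and the cosine transform of $(s-|y|)_+$ is $2(1-\cos(s\xi))/\xi^2$. Therefore
$$
\widehat g(\xi)=\frac2{\xi^2}\int\big(\cos(\xi s)-\cos\xi\big)\,\Pi(ds),\qquad
\widehat g(0)=\int(1-s^2)\,\Pi(ds)\le1,
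$$
and $g$ has all the required properties.
\end{proof}

\end{document}
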